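\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Norm}[1]{\| #1 \|}
\newcommand{\Normtr}[1]{\lvert\!\lvert\!\lvert #1 \rvert\!\rvert\!\rvert}
\newcommand{\bbU}{\mathbb{U}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbY}{\mathbb{Y}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Tot}{\mathrm{tot}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Inf-sup theory in arbitrary open sets]{Inf-sup theory for the divergence and for the quasi-static Biot equations in arbitrary open sets}
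\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stability of the Biot and Stokes equations rests on the inf-sup condition for the divergence. This condition degenerates in thin or perforated domains and may fail in rough or unbounded ones. We prove a replacement that holds in every open subset of $\R^d$, $d\ge2$: the dual norm of the pressure gradient is equivalent to the energy of an explicit scalar network, with constants depending only on $d$. We infer a two-sided stability estimate for the Biot equations that is robust with respect to the domain as well as the material parameters, and we characterize the sets of finite measure where the classical inf-sup condition holds. We also settle a long-standing question in the theory of viscous flow: in any open set of finite measure, every divergence-free field in $H^1_0$ is a limit of smooth divergence-free fields with compact support.
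\end{abstract}

\maketitle

\section{Introduction}

Kreuzer and Zanotti \cite{KZ} showed that the quasi-static Biot equations in a bounded Lipschitz domain $\Omega$ define an isomorphism, with bounds independent of the material parameters and of the final time. For a clamped medium, the domain enters their bounds only through the inf-sup condition
\begin{equation}\label{E:necas}
\beta\Norm{p}\le |p|_*:=\sup_{0\ne v\in C_c^\infty(\Omega)^d}\frac{\int_\Omega p\Div v}{\Norm{\nabla v}}\le\Norm{p}
\qquad\text{for } p\in L^2_0(\Omega).
\end{equation}
The same condition underlies the theory of the Stokes equations and of nearly incompressible elasticity, and it is fragile. The best constant $\beta=\beta(\Omega)$ degenerates in elongated domains \cite{Dob} and in finely perforated ones \cite{All}, and it vanishes in the presence of an outward cusp. As observed in \cite[Remark~2.4]{KZ}, it rules out a test case as simple as an infinite strip.

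In this paper, we identify the seminorm $|\cdot|_*$ for \emph{every} open set. A test on the capacity of $\R^d\setminus\Omega$ selects certain dyadic cubes, which we call pores. They are the nodes of a network, and a map $\pi$ assigns a node to each point of $\Omega$. Our main result is
\begin{equation}\label{E:intro-main}
|p|_*^2\eqsim\inf_c\Big(\Norm{p-c\circ\pi}^2+E(c)\Big)\qquad\text{for all }p\in L^2_{\mathrm{loc}}(\Omega).
\end{equation}
Here $c$ ranges over the real functions on the nodes, $E(c)$ is a weighted sum of squared differences along the edges, and the constants depend only on $d$. Thus the Schur complement of the Stokes system is always spectrally equivalent to a scalar diffusion model, of the kind used for porous media since Fatt \cite{Fatt}.

The equivalence \eqref{E:intro-main} removes the domain from the constants in \cite{KZ}. It also has a less expected consequence. The right-hand side does not increase when $p$ is truncated. Hence truncations are bounded with respect to $|\cdot|_*$, although the Stokes system has no maximum principle. We deduce that
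\begin{equation}\label{E:intro-density}
\overline{\{v\in C_c^\infty(\Omega)^d\mid\Div v=0\}}^{\,H^1}=\{v\in H^1_0(\Omega)^d\mid \Div v=0\}
\end{equation}
for every open set of finite measure. This identity is equivalent to the uniqueness of the velocity in the Stokes problem. Its validity has been studied since the works of Heywood \cite{Hey} and of Ladyzhenskaya and Solonnikov \cite{LS}, see \cite[Section~III.4]{Galdi}. It is classical for bounded Lipschitz domains \cite[Chapter~I]{Temam}, whereas Heywood found counterexamples of infinite measure. In the plane, stream functions yield it under restrictions on the complement of $\Omega$, see \v{S}ver\'ak \cite{Sve} and Del Nin and Wu \cite{DW}. To our knowledge, the case of an arbitrary bounded open set has remained open.

Earlier results on \eqref{E:necas} require geometric assumptions. The condition holds in John domains \cite{ADM}, and the John property is necessary under a separation hypothesis \cite{JKK}. Weighted substitutes are available for general bounded domains \cite{DMRT}. Uniform estimates in modified norms are known for special families, such as periodically perforated \cite{All} and slender domains \cite{SKKM}.

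The main difficulty is that the boundary may contain a fine dust, which slows the flow down without stopping it. Test fields must vanish on the dust, and cutting them off perturbs their divergence by an amount comparable to the main term. We cut off the $i$-th component by a potential that is stretched in the $i$-th direction. The gradient becomes larger, but the perturbation of the divergence becomes small and can be absorbed. The idea of trading one partial derivative against the others comes from Bourgain and Brezis \cite{BB}, who used it to construct bounded solutions of $\Div v=f$. We further use capacitary estimates in the spirit of Maz'ya \cite{Maz}, an absorption argument of Wannebo \cite{Wan}, and the local oscillations of Str\"omberg \cite{Str} and Lerner \cite{Ler}. We prove the versions of these tools that we need.

\subsection*{Contribution} We prove \eqref{E:intro-main} for all open sets (Theorem~\ref{T:main}). From it we derive a domain-robust stability estimate for the Biot equations (Theorem~\ref{T:biot}), the identity \eqref{E:intro-density} together with a criterion for sets of infinite measure (Theorem~\ref{T:density}), and the value of $\beta(\Omega)$ up to a dimensional factor (Corollary~\ref{C:beta}).

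\subsection*{Organization} Section~\ref{S:setting} introduces the equations and the network. Section~\ref{S:main} contains the main theorem and its proof. Section~\ref{S:biot} treats the Biot equations, and Section~\ref{S:further} collects the other consequences.

\subsection*{Notation} Throughout, $\Omega\subseteq\R^d$, $d\ge2$, is a nonempty open set and $K:=\R^d\setminus\Omega$. Functions on $\Omega$ are extended by zero, and $\Norm{\cdot}$ is the $L^2(\R^d)$-norm. The space $L^2_0(\Omega)$ consists of the $L^2$ functions with zero mean. For a Hilbert space $\mathbb X$, the symbols $L^2(\mathbb X)$, $L^\infty(\mathbb X)$ and $H^1(\mathbb X)$ refer to the time interval $(0,T)$. The letters $P,Q,R,S$ denote half-open dyadic cubes. The side length of $Q$ is $h_Q$, and $aQ$ is the closed concentric cube of side $ah_Q$. We write $M$ for the Hardy--Littlewood maximal operator. The constants hidden in $\lesssim$ and $\eqsim$ depend \emph{only on $d$}.

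\section{Biot equations and pore network}\label{S:setting}

\subsection{Weak formulation}\label{SS:weak}
We consider the equations
\begin{align*}
-\Div\big(2\mu\nabla_Su+(\lambda\Div u-\alpha p)I\big)&=f_u,\\
\partial_t(\alpha\Div u+\sigma p)-\Div(\kappa\nabla p)&=f_p
\end{align*}
in $\Omega\times(0,T)$, with $u=0$ on the boundary. Here $\nabla_S$ is the symmetric gradient, and $\mu,\lambda,\alpha,\kappa>0$ and $\sigma\ge0$ are constants.

Let $\bbU$ be the completion of $C_c^\infty(\Omega)^d$ in the norm $\Norm{v}_\bbU:=\sqrt{2\mu}\Norm{\nabla_Sv}$. Integration by parts gives $\Norm{\Div v}\le\Norm{\nabla v}$ and
\begin{equation}\label{E:korn}
\mu\Norm{\nabla v}^2\le\Norm{v}_\bbU^2\le2\mu\Norm{\nabla v}^2.
\end{equation}
For the pressure, let $\bbP$ be any closed subspace of $H^1(\Omega)$ on which $\Norm{q}_\bbP:=\sqrt\kappa\Norm{\nabla q}$ is an equivalent norm. The constant in this equivalence never enters our estimates. For instance, $\bbP=H^1_0(\Omega)$ is admissible if $\Omega$ has finite measure or is bounded in one direction, and then $\bbU=H^1_0(\Omega)^d$. The space $\bbP$ is needed only in Section~\ref{S:biot}.

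Let $\calE:\bbU\to\bbU^*$ and $\calL:\bbP\to\bbP^*$ be the Riesz isometries, and let $\calD:\bbU\to L^2(\Omega)$ be the divergence. Functions in $L^2(\Omega)$ act on $\bbP$ by integration. With the total pressure and the total fluid content
\[
p_\Tot:=\lambda\calD u-\alpha p,\qquad m:=\alpha\calD u+\sigma p,
\]
the weak formulation reads, as in \cite{KZ},
\begin{equation}\label{E:weak}
\calE u+\calD^*p_\Tot=\ell_u,\qquad\partial_tm+\calL p=\ell_p,\qquad m(0)=\ell_0.
\end{equation}
The load $\ell=(\ell_u,\ell_p,\ell_0)\in L^2(\bbU^*)\times L^2(\bbP^*)\times\bbP^*$ is measured by
\[
\Norm{\ell}_{2,*}^2:=\int_0^T\big(\Norm{\ell_u}_{\bbU^*}^2+T\Norm{\ell_p}_{\bbP^*}^2\big)+\Norm{\ell_0}_{\bbP^*}^2.
\]
The first equation controls $|p_\Tot|_*$. The rest of this section prepares the description of that quantity.

\subsection{Capacity}
For $h>0$, set $\Norm{w}_h^2:=\Norm{\nabla w}^2+h^{-2}\Norm{w}^2$ and
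\[
\capa_h(B):=\inf\{\Norm{w}_h^2\mid w\in H^1(\R^d),\ w\ge1\text{ a.e. in a neighborhood of }B\}.
\]
We write `q.e.' for `outside a set of capacity zero'. The fundamental solution $\Gamma_h$ of $-\Delta+h^{-2}$ is positive and radially decreasing, has integral $h^2$, and satisfies for $|z|\le10\sqrt d\,h$
\begin{equation}\label{E:kernel}
\Gamma_h(z)\eqsim|z|^{2-d}\quad(d\ge3),\qquad\Gamma_h(z)\eqsim\log(2+h/|z|)\quad(d=2).
\end{equation}
We use the following classical facts, see \cite[Chapters~2, 6 and 9]{AH}.
\begin{enumerate}
\item[(C1)] The capacity is continuous along decreasing sequences of compact sets. The capacity of an open set $B$ is the supremum of the capacities of its compact subsets. If finite, it is attained by a function $0\le w\le1$ with $w=1$ on $B$.
\item[(C2)] Let $B$ be compact. Then $1/\capa_h(B)$ is the infimum of the energy $\iint\Gamma_h(x-y)\,d\nu(x)\,d\nu(y)$ over all probability measures $\nu$ on $B$. Moreover, $B$ carries an equilibrium measure $\nu$, which vanishes on sets of capacity zero. Its potential $w=\Gamma_h*\nu$ is lower semicontinuous and satisfies $0\le w\le1$, $w=1$ q.e.\ on $B$, and $\nu(B)=\Norm{w}_h^2=\capa_h(B)$.
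\item[(C3)] A function in $H^1(\R^d)$ belongs to $H^1_0(\Omega)$ if and only if its quasi-continuous representative vanishes q.e.\ on $K$.
\end{enumerate}
For a dyadic cube $Q$, we define the scale-invariant density
\[
\theta_Q:=h_Q^{2-d}\capa_{h_Q}(K\cap5Q).
\]
Let $\nu_Q$ and $w_Q$ be the equilibrium measure and potential of $K\cap5Q$ for $h=h_Q$. Then
\begin{equation}\label{E:wQ}
\nu_Q(\R^d)=\Norm{w_Q}_{h_Q}^2=\theta_Qh_Q^{d-2},\qquad\int w_Q=\theta_Q|Q|.
\end{equation}

\subsection{Pore network}
We fix a threshold $\theta_*>0$, depending only on $d$ and so small that \eqref{E:threshold1} and \eqref{E:threshold2} below hold. A cube $Q$ is \emph{permeable} if $\theta_Q<\theta_*$, and \emph{blocked} otherwise. A \emph{pore} is a permeable cube whose dyadic parent is blocked. The \emph{nodes} of the network are the pores and one additional symbol $\infty$.

We write $R\preceq Q$ if $R\subseteq Q$ and all cubes $S$ with $R\subseteq S\subseteq Q$ are permeable. For a permeable cube $Q$, there is at most one pore $P$ with $Q\preceq P$. We set $\pi(Q):=P$ if it exists, and $\pi(Q):=\infty$ otherwise. Note that $R\preceq Q$ implies $\pi(R)=\pi(Q)$. If $5Q\subseteq\Omega$, then $Q$ and all its subcubes are permeable. Hence we can define
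\[
\pi(x):=\pi(Q)\qquad\text{for }x\in Q\text{ with }5Q\subseteq\Omega.
\]
This assigns a node to every $x\in\Omega$.

A \emph{throat} is a pair $(P,Q)$, where $P$ is a pore and $Q$ is a permeable cube of the same size that shares a face with $P$. It joins the nodes $P$ and $\pi(Q)$. For a real function $c$ on the nodes and for $p\in L^2_{\mathrm{loc}}(\Omega)$, we set
\begin{equation}\label{E:network}
\begin{split}
E(c)&:=\sum_{\text{throats }(P,Q)}|P|\,|c(P)-c(\pi(Q))|^2,\\
[p]^2&:=\inf_c\big(\Norm{p-c\circ\pi}^2+E(c)\big).
\end{split}
\end{equation}
The function $c\circ\pi$ is locally bounded in $\Omega$. Both $[p]$ and the quantity $|p|_*$ from \eqref{E:necas} are allowed to be infinite.

\begin{remark}[Size of the pores]
Two examples, not used in the sequel, illustrate the definition. In a convex domain, the pores behave like Whitney cubes. Suppose instead that $K\subseteq\R^3$ is a periodic array of balls with radius $a$ and spacing $\varepsilon\gg a$. Then there are small pores around each ball, and also large pores whose side is of the order of the Brinkman length $\varepsilon^{3/2}a^{-1/2}$. In particular, pores may be nested and may contain many components of $K$.
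\end{remark}

\section{Two-sided bound for the divergence}\label{S:main}

The main result consists of two estimates, whose proofs we postpone.

\begin{lemma}[Boundedness]\label{L:bounded}
For all $p\in L^2_{\mathrm{loc}}(\Omega)$, we have $|p|_*\lesssim[p]$.
\end{lemma}

\begin{proof}
This is shown in Section~\ref{SS:bounded}.
\end{proof}

\begin{lemma}[Inf-sup stability]\label{L:infsup}
For all $p\in L^2_{\mathrm{loc}}(\Omega)$, we have $[p]\lesssim|p|_*$.
\end{lemma}

\begin{proof}
This is shown in Sections~\ref{SS:oscillations} and \ref{SS:infsup}.
\end{proof}

Together, they give the following theorem.

\begin{theorem}[Inf-sup theory in arbitrary open sets]\label{T:main}
For each $d\ge2$ there is a constant $C_d$ such that, for every open set $\Omega\subseteq\R^d$ and every $p\in L^2_{\mathrm{loc}}(\Omega)$,
\[
C_d^{-1}[p]\le\sup_{0\neq v\in C_c^\infty(\Omega)^d}\frac{\int_\Omega p\Div v}{\Norm{\nabla v}}\le C_d[p].
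\]
\end{theorem}

\begin{corollary}[Truncation]\label{C:truncation}
If $\Phi:\R\to\R$ is $1$-Lipschitz, then $|\Phi(p)|_*\lesssim|p|_*$.
\end{corollary}

\begin{proof}
Replacing $c$ by $\Phi\circ c$ in \eqref{E:network} shows $[\Phi(p)]\le[p]$.
\end{proof}

\begin{remark}[Comparison with \cite{ADM,DMRT}]
Constructions at the scale of Whitney cubes produce test fields $v$ for which $v/\operatorname{dist}(\cdot,K)$ is controlled along with $\nabla v$. Such fields suffice to identify $|\cdot|_*$ when Hardy's inequality holds, with constants that depend on Hardy's constant. For the periodic array above, that constant is unbounded as $a/\varepsilon\to0$. Theorem~\ref{T:main} requires test fields that flow through the array.
\end{remark}

\subsection{Wiener sums and packing}
The first lemma says that $K$ is thin at all scales around a point where the potential is small. Its constants do not depend on $\theta_*$.

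\begin{lemma}[Wiener sums]\label{L:wiener}
There is $t_0\in(0,\frac12]$, depending only on $d$, with the following property. Let $w_Q(x)\le t_0$, and let $\mathcal W$ be the family of all cubes $R$ with $x\in4R$ and $5R\subseteq5Q$. Then
\begin{equation}\label{E:wiener}
\theta_R\lesssim h_R^{2-d}\nu_Q(7R)\quad\text{for }R\in\mathcal W,
\qquad\text{and}\qquad
\sum_{R\in\mathcal W}\theta_R\lesssim w_Q(x).
\end{equation}
\end{lemma}

\begin{proof}
Let $R\in\mathcal W$. For $y\in5R$ and $z\in5Q$, we have
\[
\Gamma_{h_Q}(y-z)\lesssim\Gamma_{h_R}(y-z)\one_{7R}(z)+\Gamma_{h_Q}(x-z).
\]
Indeed, if $z\notin7R$, then $|x-z|\lesssim|y-z|$ and we use \eqref{E:kernel}. If $z\in7R$ and $d\ge3$, the first term suffices. If $z\in7R$ and $d=2$, the change of scale adds at most a multiple of $\log(h_Q/h_R)$. This is controlled by the second term, because $|x-z|\lesssim h_R$.

Integration against $\nu_Q$ gives, with $C=C(d)\ge1$,
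\[
w_Q(y)\le C\int_{7R}\Gamma_{h_R}(y-z)\,d\nu_Q(z)+Cw_Q(x).
\]
Set $t_0:=1/(2C)$ and integrate in $y$ against $\nu_R$. Since $w_Q=1$ holds $\nu_R$-a.e., we obtain
\[
\tfrac12\nu_R(\R^d)\le C\int_{7R}w_R\,d\nu_Q\le C\nu_Q(7R).
\]
This is the first claim. The family $\mathcal W$ contains boundedly many cubes of each size $h\le h_Q$, and $z\in7R$ implies $h_R\gtrsim|x-z|$. Hence $\sum_{R\in\mathcal W}h_R^{2-d}\one_{7R}(z)\lesssim\Gamma_{h_Q}(x-z)$ for $z\in5Q$. Integrating against $\nu_Q$ yields the second claim.
\end{proof}

Our first condition on the threshold is
\begin{equation}\label{E:threshold1}
\theta_*\le t_0/4.
\end{equation}
Once $\theta_*$ is fixed, we choose $t_1\in(0,t_0]$, depending only on $d$, such that
\begin{equation}\label{E:t1}
w_Q(x)\le t_1\quad\Longrightarrow\quad\text{all cubes in $\mathcal W$ are permeable}.
\end{equation}

\begin{lemma}[Packing]\label{L:packing}
Let $\calS$ be a family of permeable cubes. Assume that there are sets $U_Q\subseteq Q$ with $|U_Q|\ge|Q|/2$, such that $U_Q\cap U_R=\emptyset$ whenever $Q\ne R$ and $\pi(Q)=\pi(R)$. Then, for all measurable $g\ge0$,
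\[
\sum_{Q\in\calS}|Q|\inf_Qg\lesssim\int_{\R^d}g.
\]
In particular, this holds for the family of all pores.
\end{lemma}

\begin{proof}
Set $U_Q':=U_Q\cap\{w_Q\le t_0\}$. By \eqref{E:wQ} and \eqref{E:threshold1}, we have $|U_Q'|\ge|Q|/4$. Suppose that $x$ lies in the sets $U'_{Q_j}$ for cubes $Q_1\subsetneq\dots\subsetneq Q_k$. The nodes $\pi(Q_j)$ are distinct, so there is a blocked cube between any two consecutive $Q_j$. Lemma~\ref{L:wiener}, applied to $Q_k$, gives $(k-1)\theta_*\lesssim1$. Thus the sets $U'_Q$ have bounded overlap, and the estimate follows. For the pores, take $U_P:=P$.
\end{proof}

\subsection{Boundedness}\label{SS:bounded}
Hardy's inequality is replaced by the next lemma, which holds in every open set. The final step of its proof follows \cite{Wan}.

\begin{lemma}[Hardy inequality on blocked cubes]\label{L:hardy}
For $v\in C_c^\infty(\Omega)$, we have
\[
\sum_{Q\text{ blocked}}h_Q^{-2}\int_Qv^2\lesssim\Norm{\nabla v}^2.
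\]
\end{lemma}

\begin{proof}
Let $z$ be Lipschitz with compact support in $\Omega$. Let $Q$ be blocked, let $6\le a\le7$, and let $\bar z$ be the mean of $z$ on $aQ$. Take a cutoff $\zeta$ that is supported in $6Q$ and equals one near $5Q$, with $|\nabla\zeta|\lesssim h_Q^{-1}$. The function $\zeta(\bar z-z)$ equals $\bar z$ near $K\cap5Q$. By the Poincar\'e inequality, $\theta_*h_Q^{d-2}\bar z^2\lesssim\int_{aQ}|\nabla z|^2$, and therefore $h_Q^{-2}\int_{aQ}z^2\lesssim\int_{aQ}|\nabla z|^2$. Averaging in $a$ gives
\begin{equation}\label{E:local-hardy}
h_Q^{-2}\int\chi_Qz^2\lesssim\int\chi_Q|\nabla z|^2,\qquad\chi_Q:=\int_6^74(7-a)^3\one_{aQ}\,da.
\end{equation}
We have $\one_{6Q}\le\chi_Q\le\one_{7Q}$ and $|\nabla\chi_Q|\lesssim h_Q^{-1}\chi_Q^{3/4}$.

Let $Q$ now range over a finite family of blocked cubes, and define
\[
n:=\sum_Q\chi_Q,\qquad n_h:=\sum_{h_Q\ge h}\chi_Q,\qquad\rho:=\max_Qh_Q^{-1}\chi_Q^{1/2}.
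\]
At each point, boundedly many cubes of each size contribute, and $\chi_Q\le\min\{1,(\rho h_Q)^2\}$. Summing over dyadic $h$, we find
\[
|\nabla n|\lesssim\sum_hh^{-1}\min\{1,(\rho h)^{3/2}\}\lesssim\rho.
\]
Moreover, if $Q$ attains the maximum in $\rho$ at some point, then at that point
\[
n-n_{h_Q}\lesssim\sum_{h<h_Q}(\rho h)^2\le(\rho h_Q)^2\le1.
\]

Let $0<\varepsilon\le1$. Since $|\nabla n_h|\lesssim1/h$, the weight $e^{\varepsilon n_{h_Q}}$ is comparable to a constant on $7Q$ and can be inserted in \eqref{E:local-hardy}. Hence
\begin{align*}
\int\rho^2e^{\varepsilon n}z^2&\lesssim\sum_Qh_Q^{-2}\int\chi_Qe^{\varepsilon n_{h_Q}}z^2\\
&\lesssim\int\sum_h(n_h-n_{2h})e^{\varepsilon n_h}|\nabla z|^2\lesssim\frac1\varepsilon\int e^{\varepsilon n}|\nabla z|^2.
\end{align*}
In the last step we used $0\le n_h-n_{2h}\lesssim1$ to compare the sum with $\int_0^ne^{\varepsilon t}\,dt$. The choice $z=e^{-\varepsilon n/2}v$ yields
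\[
\int\rho^2v^2\lesssim\frac1\varepsilon\Norm{\nabla v}^2+\varepsilon\int\rho^2v^2.
\]
We absorb the last term by fixing a small $\varepsilon=\varepsilon(d)$. Since $\sum_Qh_Q^{-2}\one_Q\le\frac43\rho^2$ and the finite family is arbitrary, the claim follows.
\end{proof}

We now prove Lemma~\ref{L:bounded}. Let $v\in C_c^\infty(\Omega)^d$ and let $c$ be a function on the nodes. It suffices to show
\begin{equation}\label{E:flux}
\Big|\int(c\circ\pi)\Div v\Big|\lesssim E(c)^{1/2}\Norm{\nabla v}.
\end{equation}
Take a uniform dyadic grid so fine that $5R\subseteq\Omega$ for each of its cubes $R$ whose closure meets the support of $v$. By the divergence theorem, the integral in \eqref{E:flux} is a sum over the faces of the grid. The common face of $R_+$ and $R_-$ contributes the flux of $v$ times $c(\pi(R_+))-c(\pi(R_-))$.

Suppose $\pi(R_+)\ne\pi(R_-)$. We label the cubes so that $P:=\pi(R_+)$ is not larger than $\pi(R_-)$, regarding $\infty$ as infinitely large. Let $Q\supseteq R_-$ be the cube of side $h_P$. Then $R_-\preceq Q$, so $\pi(Q)=\pi(R_-)\neq P$ and in particular $Q\ne P$. Thus $(P,Q)$ is a throat, and the face under consideration lies in $\partial P$. We conclude
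\[
\Big|\int(c\circ\pi)\Div v\Big|\le\sum_{\text{throats }(P,Q)}|c(P)-c(\pi(Q))|\int_{\partial P}|v|.
\]
Each pore is the first entry of at most $2d$ throats. The trace inequality in $W^{1,1}(P)$ gives
\[
\sum_{\text{pores }P}\frac1{|P|}\Big(\int_{\partial P}|v|\Big)^2\lesssim\sum_{\text{pores }P}\Big(h_P^{-2}\int_P|v|^2+|P|\inf_P(M|\nabla v|)^2\Big)\lesssim\Norm{\nabla v}^2.
\]
Here we applied Lemma~\ref{L:hardy} to the parents of the pores, and then Lemma~\ref{L:packing} and the maximal theorem. The Cauchy--Schwarz inequality proves \eqref{E:flux}.

\subsection{Local oscillations}\label{SS:oscillations}
A permeable cube may contain small, almost sealed cavities, where the pressure is not controlled. We therefore use medians instead of means. Let $p\in L^2_{\mathrm{loc}}(\Omega)$, extended by zero, and let $p_Q$ be a median of $p$ on $Q$. For $0<\delta\le\eta:=2^{-d-3}$, set
\[
\omega_\delta(Q):=\min\big\{b\ge0\;\big|\;|\{x\in3Q:|p(x)-a|>b\}|\le\delta|Q|\text{ for some }a\in\R\big\}.
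\]
By Fatou's lemma, the minimum exists and is lower semicontinuous with respect to a.e.\ convergence of $p$. Let $X_Q^\delta:=\{x\in 3Q:|p(x)-a|>\omega_\delta(Q)\}$, for an optimal $a$. If $X_Q^\delta$ occupies less than half of a cube $R\subseteq3Q$, then $|p_R-a|\le\omega_\delta(Q)$. Consequently,
\begin{equation}\label{E:median}
\begin{aligned}
|p_R-p_Q|&\le2\omega_\delta(Q)&&\text{if $R\subseteq3Q$ and $|R\cap X^\delta_Q|<|R|/2$},\\
|p-p_Q|&\le2\omega_\delta(Q)&&\text{on }3Q\setminus X^\delta_Q.
\end{aligned}
\end{equation}
The first line applies, in particular, to all $R\subseteq3Q$ with $h_R\ge h_Q/2$. We abbreviate $\omega:=\omega_\eta$ and define, with $\sup\emptyset:=0$,
\begin{align*}
M^\#p(x)&:=\sup\{\omega(Q)\mid Q\text{ permeable},\ x\in3Q\},\\
Np(x)&:=\sup\{|p_R-p_Q|\mid x\in R\preceq Q\}.
\end{align*}
Medians converge to $p$ at Lebesgue points. Hence, for a.e.\ $x\in\Omega$,
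\begin{equation}\label{E:pointwise}
|p(x)-p_Q|\le Np(x)\quad\text{if $x\in Q$ and all $R$ with $x\in R\subseteq Q$ are permeable}.
\end{equation}

\begin{lemma}[Control by local oscillations]\label{L:FS}
We have $\Norm{Np}+[p]\lesssim\Norm{M^\#p}$.
\end{lemma}

\begin{proof}
We may assume that the right-hand side is finite.

\emph{Step 1: the bound for $Np$.} We use a stopping time argument as in \cite{Ler}. By monotone convergence, we may restrict the supremum in $Np$ to cubes of side at most $L$, for a fixed dyadic number $L$. Call a permeable cube a root if it has side $L$, or if it is a pore of smaller side. The tree of a root $P$ consists of all $Q\preceq P$. Any two cubes $R\preceq Q$ with $h_Q\le L$ belong to a common tree.

The stopping cubes of a cube $Q$ are the maximal $R\subseteq Q$ with $|R\cap X_Q^\eta|>2^{-d-2}|R|$. They are proper subcubes and cover at most half of $Q$. Let $U_Q$ be the rest of $Q$. If $R\subseteq Q$ is not strictly contained in a stopping cube, then $|R\cap X_Q^\eta|\le|R|/4$, and \eqref{E:median} gives $|p_R-p_Q|\le2\omega(Q)$.

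Let $\calS_P$ be the smallest family that contains the root $P$ and, with each member, those of its stopping cubes that lie in the tree of $P$. For $R$ in that tree, we telescope along the members of $\calS_P$ containing $R$ and find
\[
|p_R-p_P|\le2g_P\quad\text{on }R,\qquad g_P:=\sum_{Q\in\calS_P}\omega(Q)\one_Q.
\]
Hence $Np\le4\sup_Pg_P$. The sets $U_Q$, $Q\in\calS_P$, are disjoint. Thus, for $\varphi\ge0$,
\[
\int g_P\,\varphi\le2\sum_{Q\in\calS_P}\omega(Q)\int_{U_Q}M\varphi\lesssim\Big(\sum_{Q\in\calS_P}\omega(Q)^2|Q|\Big)^{1/2}\Norm{\varphi}.
\]
Distinct roots with the same value of $\pi$ have side $L$ and are disjoint. So Lemma~\ref{L:packing} applies to the union of all $\calS_P$, and
\[
\Norm{Np}^2\lesssim\sum_P\Norm{g_P}^2\lesssim\sum_P\sum_{Q\in\calS_P}\omega(Q)^2|Q|\lesssim\Norm{M^\#p}^2.
\]

\emph{Step 2: the bound for $[p]$.} Set $c(P):=p_P$ for each pore $P$. If $\pi(Q)=\infty$, then all ancestors $S$ of $Q$ are permeable and satisfy $\omega(S)\le|S|^{-1/2}\Norm{M^\#p}$. By \eqref{E:median}, their medians converge. The limit does not depend on $Q$, because sufficiently large ancestors of two given cubes coincide or touch. We call it $c(\infty)$. If there is no such $Q$, the value $c(\infty)$ is irrelevant.

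By \eqref{E:pointwise}, we have $|p-c\circ\pi|\le Np$ a.e.\ in $\Omega$. For a throat $(P,Q)$, \eqref{E:median} gives
\[
|c(P)-c(\pi(Q))|\le2\omega(P)+\inf_QNp\lesssim\inf_P\big(M^\#p+M(Np)\big).
\]
Lemma~\ref{L:packing} and Step~1 yield $E(c)\lesssim\Norm{M^\#p}^2$, which completes the proof.
\end{proof}

\subsection{Inf-sup stability}\label{SS:infsup}
In view of Lemma~\ref{L:FS}, it remains to prove
\begin{equation}\label{E:goal}
\Norm{M^\#p}\lesssim|p|_*.
\end{equation}

We may assume $p\in L^2(\Omega)$. Indeed, exhaust $\Omega$ by an increasing sequence of open sets $\Omega_k\Subset\Omega$ and set $p_k:=p\one_{\Omega_k}$. By (C1), each cube that is permeable for $\Omega$ is permeable for $\Omega_k$ when $k$ is large. The semicontinuity of $\omega$ gives $M^\#p\le\liminf_kM^\#_kp_k$, where $M_k^\#$ refers to $\Omega_k$. The seminorm $|p_k|_*$ on $\Omega_k$ is at most $|p|_*$, so the general case follows by Fatou's lemma.

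For $p\in L^2(\Omega)$, Chebyshev's inequality gives $M^\#p\lesssim Mp$. Thus the left-hand side of \eqref{E:goal} is finite. The Riesz theorem provides a matrix field $F$ with
\begin{equation}\label{E:F}
\Norm{F}=|p|_*,\qquad\int p\Div v=\int F:\nabla v\quad\text{for all }v\in H^1_0(\Omega)^d.
\end{equation}
We set
\[
\eta':=\frac{\eta}{4\cdot3^d},\qquad s:=4(d+1),\qquad s':=\frac s{s-1}<2,\qquad H_R:=3R\cap\{w_R\le t_1\}.
\]
The key estimate concerns cubes whose density is far below the threshold.

\begin{lemma}[Anisotropic cutoff]\label{L:cutoff}
There is $A_0=A_0(d)\geq 2$ such that, for $A\ge A_0$ and $\theta_R\le A^{-4d}$,
\[
\omega_{\eta'}(R)\lesssim\Big(\frac1{|R|}\int_{3R}|F|^{s'}\Big)^{1/s'}+\Big(\frac{\theta_R}{|R|}\int_{H_R}\big(A|F|^2+A^{-1}|p-p_R|^2\big)\Big)^{1/2}.
\]
The hidden constant is independent of $A$.
\end{lemma}

\begin{proof}
By scaling, let $h_R=1$, and write $\theta:=\theta_R$. The set $B:=\{w_R>t_1\}$ is open and contains q.e.\ point of $K\cap5R$. Testing with $w_R/t_1$ shows $\capa_1(B)\lesssim\theta$.

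\emph{Step 1: the cutoff functions.} Let $J_i$ be the linear map that divides the $i$-th coordinate by $A$. It does not increase distances, and $\Gamma_1$ is radially decreasing. Hence the push-forward by $J_i$ does not decrease the energy of a measure. By (C2) and (C1), we get $\capa_1(J_iB)\le\capa_1(B)\lesssim\theta$. Let $\psi_i$ attain the capacity of $J_iB$ and set
\[
\phi_i:=\max\{2\psi_i-1,0\}\circ J_i,\qquad Y:=\bigcup_{i=1}^d\{\phi_i>0\}.
\]
Then $0\le\phi_i\le1$ and $\phi_i=1$ on $B$. A change of variables and the embedding $H^1(\R^d)\subseteq L^{2+2/d}(\R^d)$ give
\begin{equation}\label{E:phi}
\Norm{\partial_i\phi_i}^2\lesssim A^{-1}\theta,\qquad\Norm{\nabla\phi_i}^2\lesssim A\theta,\qquad|Y|\lesssim A\theta^{1+1/d}.
\end{equation}
We choose $A_0$ so large that $|Y|\le\eta'/2$.

\emph{Step 2: the test field.} Let $a$ be a median of $p$ on $D:=3R\setminus Y$. There is a function $f$ with zero mean, vanishing outside $D$, such that $|f|\le1$ and $(p-a)f=|p-a|$ on $D$. By Bogovski\u\i's theorem on a cube \cite[Theorem~III.3.1]{Galdi}, there is $Z\in W^{1,s}(\R^d)^d$, vanishing outside $3R$, with $\Div Z=f$ and $\Norm{\nabla Z}_{L^s}\lesssim1$. Since $s>d$, we also have $\Norm{Z}_{L^\infty}\lesssim1$. Define
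\[
v_i:=(1-\phi_i)Z_i,\qquad i=1,\dots,d.
\]
This field vanishes on the open sets $B$ and $\R^d\setminus3R$. Hence $v\in H^1_0(\Omega)^d$ by (C3). Moreover,
\[
\Div v=f-e,\qquad e:=\sum_{i=1}^d\big(\phi_i\,\partial_iZ_i+Z_i\,\partial_i\phi_i\big).
\]
Both $f$ and $\Div v$ have zero mean and vanish outside $3R\setminus B=H_R$, so the same holds for $e$. Only the small derivative of $\phi_i$ appears in $e$. By H\"older's inequality, \eqref{E:phi} and the identity $(1+\frac1d)(1-\frac2s)=1+\frac1{2d}$, we obtain
\[
\Norm{e}^2\lesssim|Y|^{1-2/s}+A^{-1}\theta\lesssim A\theta^{1+\frac1{2d}}+A^{-1}\theta\lesssim A^{-1}\theta.
\]

\emph{Step 3: conclusion.} By \eqref{E:F},
\[
\int_D|p-a|=\int pf=\int F:\nabla v+\int_{H_R}(p-p_R)\,e.
\]
We have $|\nabla v|\lesssim|\nabla Z|+\one_{H_R}\sum_i|\nabla\phi_i|$. Thus H\"older's inequality bounds $\int_D|p-a|$ by the right-hand side of the claimed estimate. Since $|Y|\le\eta'/2$, Chebyshev's inequality gives $\omega_{\eta'}(R)\le\frac2{\eta'}\int_D|p-a|$.
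\end{proof}

A general permeable cube does not satisfy the assumption of Lemma~\ref{L:cutoff}. We cross it along rows of small cubes that do. It is essential that the constants below do not depend on the size of these cubes.

\begin{lemma}[Crossing a permeable cube]\label{L:rows}
Let $Q$ be permeable and let $r\le\frac12$ be a dyadic number. There is a family $\calR(Q)$ of cubes $R\subseteq3Q$ with $h_R=rh_Q$ and $\theta_R\le r$, such that
\[
r^{d-2}\sum_{R\in\calR(Q)}\theta_R\lesssim\theta_Q\qquad\text{and}\qquad\omega(Q)\lesssim r^{d-1}\sum_{R\in\calR(Q)}\omega_{\eta'}(R).
\]
\end{lemma}

\begin{proof}
Let $h_Q=1$ and divide $3Q$ into dyadic cubes of side $r$. Let $\calR'$ consist of those containing a point where $w_Q\le t_0$. The first part of \eqref{E:wiener}, the bounded overlap of the cubes $7R$ and \eqref{E:wQ} give
\[
r^{d-2}\sum_{R\in\calR'}\theta_R\lesssim\theta_Q.
\]
Set $\calR(Q):=\{R\in\calR'\mid\theta_R\le r\}$. The first claim follows, and so does $\#(\calR'\setminus\calR(Q))\lesssim\theta_Qr^{1-d}$.

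In each coordinate direction $i$, the small cubes form $(3/r)^{d-1}$ rows. Suppose that a row contains a cube outside $\calR'$. Then $w_Q>t_0$ on that cube. On a.e.\ line along the row, we therefore have $t_0^2\le\int_\R(|\partial_iw_Q|^2+w_Q^2)$. By \eqref{E:wQ}, the number of such rows is $\lesssim\theta_Qr^{1-d}$. Altogether, the proportion of rows that are not entirely made of cubes in $\calR(Q)$ is at most $C_1\theta_Q$. The constant $C_1$ depends on $d$, but neither on $r$ nor on $\theta_*$. Our second and last condition on the threshold is
\begin{equation}\label{E:threshold2}
d\,C_1\theta_*\le\eta'.
\end{equation}

Pick $x$ and $y$ independently and uniformly in $3Q$. Join them by changing one coordinate at a time. The $i$-th segment of this path lies in a row of direction $i$, which is uniformly distributed. Set $\Sigma:=r^{d-1}\sum_{R\in\calR(Q)}\omega_{\eta'}(R)$ and consider the following events.
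\begin{itemize}
\item All cubes in the $d$ rows belong to $\calR(Q)$. This fails with probability at most $\eta'$, by \eqref{E:threshold2}.
\item Neither $x$ nor $y$ lies in the set $X_R^{\eta'}$ of the small cube $R$ containing it. This fails with probability at most $2\eta'$.
\item The sum of $\omega_{\eta'}(R)$ over the cubes of $\calR(Q)$ in the $d$ rows is at most $d\Sigma/\eta'$. This fails with probability at most $\eta'$, by Markov's inequality.
\end{itemize}
If all three events occur, we apply \eqref{E:median} at the two endpoints and to consecutive cubes along the path. This gives $|p(x)-p(y)|\lesssim\Sigma$. By Fubini's theorem, there is $y$ such that this bound holds for all $x\in3Q$ outside a set of measure at most $4\eta'3^d=\eta$. Hence $\omega(Q)\lesssim\Sigma$.
\end{proof}

We now prove \eqref{E:goal}. Let $A\ge A_0$ be a power of two such that $r:=A^{-4d}<\theta_*$. We denote by $C_A$ any constant depending on $d$ and $A$. The hidden constants remain independent of $A$.

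Let $Q$ be permeable and $R\in\calR(Q)$. For a.e.\ $x\in H_R$, the cube $S\ni x$ of side $h_R/2$ lies in $3R$, so that $5S\subseteq5R$. By \eqref{E:t1}, all subcubes of $S$ containing $x$ are permeable. The cube $R$ is permeable as well. Therefore \eqref{E:pointwise} and \eqref{E:median} give
\[
|p-p_R|\le Np+2M^\#p\qquad\text{a.e. on }H_R.
\]
Define
\[
W:=A|F|^2+A^{-1}(Np+2M^\#p)^2,\qquad b_Q^2:=\frac{\theta_Q}{|Q|}\sum_{R\in\calR(Q)}\int_{H_R}W.
\]
The Cauchy--Schwarz inequality and the first estimate in Lemma~\ref{L:rows} show
\[
r^{d-1}\sum_{R\in\calR(Q)}\Big(\frac{\theta_R}{|R|}\int_{H_R}W\Big)^{1/2}
=\sum_{R\in\calR(Q)}\big(r^{d-2}\theta_R\big)^{1/2}\Big(\frac1{|Q|}\int_{H_R}W\Big)^{1/2}\lesssim b_Q.
\]
Combining the second estimate in Lemma~\ref{L:rows} with Lemma~\ref{L:cutoff}, we obtain
\[
\omega(Q)\lesssim C_A\big(M(|F|^{s'})\big)^{1/s'}+b_Q\qquad\text{on }3Q.
\]
Since $s'<2$, the maximal theorem yields
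\begin{equation}\label{E:almost}
\Norm{M^\#p}^2\lesssim C_A\Norm{F}^2+\sum_{Q\text{ permeable}}|Q|\,b_Q^2.
\end{equation}

To bound the sum, we claim that
\begin{equation}\label{E:overlap}
\sum_{Q\text{ permeable}}\theta_Q\sum_{R\in\calR(Q)}\one_{H_R}(x)\lesssim\log A\qquad\text{for all }x\in\R^d.
\end{equation}
Each contributing $Q$ satisfies $x\in4Q$, and its inner sum is at most $4^d$. Consider finitely many contributing cubes. Let $Q_1$ be a largest one and choose $R_1\in\calR(Q_1)$ with $x\in H_{R_1}$. The cubes with $h_Q\le h_{R_1}/8$ satisfy $5Q\subseteq5R_1$. By Lemma~\ref{L:wiener}, applied to $R_1$, the sum of their densities is $\lesssim1$. The other cubes have at most $\log_2(8/r)$ different sizes, there are boundedly many of each size, and $\theta_Q\le1$. This proves \eqref{E:overlap}.

We insert \eqref{E:overlap} into \eqref{E:almost} and use $\Norm{Np}\lesssim\Norm{M^\#p}$ from Lemma~\ref{L:FS}. The result is
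\[
\Norm{M^\#p}^2\lesssim C_A\Norm{F}^2+\frac{\log A}{A}\Norm{M^\#p}^2.
\]
The last term is finite, and it can be absorbed by fixing a large $A=A(d)$. Since $\Norm{F}=|p|_*$, this proves \eqref{E:goal} and Lemma~\ref{L:infsup}.

\section{Well-posedness of the weak formulation}\label{S:biot}

We return to the setting of Section~\ref{SS:weak}. On the space
\[
\bbY_1:=\{(u,p)\in L^2(\bbU)\times L^2(\bbP)\mid m\in H^1(\bbP^*)\}
\]
we use the trial norm
\[
\Norm{(u,p)}_1^2:=\int_0^T\Big(\Norm{u}_\bbU^2+\frac1\mu[p_\Tot]^2+T\Norm{\partial_tm+\calL p}_{\bbP^*}^2\Big)+\Norm{m(0)}_{\bbP^*}^2.
\]
This is the norm of \cite[Remark~2.8]{KZ}, with $[p_\Tot]$ in place of $\Norm{p_\Tot}$. As in that reference, the trial space is the completion $\overline\bbY_1$, and all quantities controlled by $\Norm{\cdot}_1$ are extended to it by continuity. For the fluid pressure, we define
\[
\Normtr{p}^2:=\sigma\Norm{p}^2+\alpha^2\inf_c\Big(\frac{\Norm{p-c\circ\pi}^2}{\mu+\lambda}+\frac{E(c)}{\mu}\Big).
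\]

\begin{theorem}[Domain-robust well-posedness]\label{T:biot}
For every $\ell\in L^2(\bbU^*)\times L^2(\bbP^*)\times\bbP^*$, problem \eqref{E:weak} has exactly one solution $(u,p)\in\overline\bbY_1$. It satisfies
\[
\Norm{(u,p)}_1^2\eqsim\Norm{\ell}_{2,*}^2\qquad\text{and}\qquad
\Norm{m}_{L^\infty(\bbP^*)}^2+\int_0^T\big(\lambda\Norm{\calD u}^2+\Normtr{p}^2\big)\lesssim\Norm{\ell}_{2,*}^2.
\]
The constants depend only on $d$. In particular, they are independent of $\Omega$, of $\bbP$, of $T$ and of the material parameters.
\end{theorem}

\begin{proof}
Theorem~\ref{T:main} and \eqref{E:korn} give
\begin{equation}\label{E:Dstar}
\Norm{\calD^*q}_{\bbU^*}^2\eqsim\mu^{-1}[q]^2\qquad\text{for }q\in L^2(\Omega).
\end{equation}
Let $(u,p)\in\bbY_1$ and define $\ell$ by \eqref{E:weak}. Then \eqref{E:Dstar} implies $\Norm{\ell}_{2,*}\lesssim\Norm{(u,p)}_1$.

For the converse, we test the first equation with $u$ and the second one with $\calL^{-1}m$. The coupling terms cancel, as in \cite{KZ}, and we get
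\[
\frac12\frac{d}{dt}\Norm{m}_{\bbP^*}^2+\Norm{u}_\bbU^2+\lambda\Norm{\calD u}^2+\sigma\Norm{p}^2=\langle\ell_u,u\rangle+\langle\ell_p,\calL^{-1}m\rangle.
\]
The time integral of the last term is at most $\sqrt T\Norm{\ell_p}_{L^2(\bbP^*)}\Norm{m}_{L^\infty(\bbP^*)}$. Young's inequality gives
\[
\Norm{m}_{L^\infty(\bbP^*)}^2+\int_0^T\big(\Norm{u}_\bbU^2+\lambda\Norm{\calD u}^2+\sigma\Norm{p}^2\big)\lesssim\Norm{\ell}_{2,*}^2.
\]
Since $\calD^*p_\Tot=\ell_u-\calE u$, the equivalence \eqref{E:Dstar} controls $\mu^{-1}[p_\Tot]^2$. Hence $\Norm{(u,p)}_1\lesssim\Norm{\ell}_{2,*}$. Moreover, $\alpha p=\lambda\calD u-p_\Tot$ implies, for every $c$,
\[
\frac{\Norm{\alpha p+c\circ\pi}^2}{\mu+\lambda}+\frac{E(c)}\mu\le2\lambda\Norm{\calD u}^2+\frac2\mu\big(\Norm{p_\Tot-c\circ\pi}^2+E(c)\big).
\]
Taking the infimum bounds $\Normtr{p}$.

It remains to check that the loads generated by $\bbY_1$ are dense. Fix $\ell_u$ in the dense subspace $H^1(\bbU^*)$ of $L^2(\bbU^*)$. With $\calQ:=\calE+\lambda\calD^*\calD$, the first equation reads $u=\calQ^{-1}(\ell_u+\alpha\calD^*p)$. Set
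\[
g:=\alpha\calD\calQ^{-1}\ell_u\in H^1(\bbP^*),\qquad\mathcal A:=\calL^{-1}(\sigma+\alpha^2\calD\calQ^{-1}\calD^*).
\]
For $p\in H^1(\bbP)$, the other two equations become
\[
\mathcal A\,\partial_tp+p=\calL^{-1}(\ell_p-\partial_tg),\qquad\mathcal A\,p(0)=\calL^{-1}(\ell_0-g(0)).
\]
The operator $\mathcal A$ is bounded, self-adjoint and nonnegative on $\bbP$. It is injective, because $\mathcal Ap=0$ implies $\calD^*p=0$, that is, $\nabla p=0$. So its spectral subspaces for the intervals $[\varepsilon,\infty)$, $\varepsilon>0$, have dense union. If both right-hand sides take values in one of these subspaces, the problem is a linear ordinary differential equation with a bounded operator, and it has a solution in $H^1(\bbP)$. The corresponding pairs $(\ell_p,\ell_0)$ are dense in $L^2(\bbP^*)\times\bbP^*$.
\end{proof}

\begin{remark}[Comparison with \cite{KZ}]
If \eqref{E:necas} holds with $\beta>0$, then $\beta\Norm{q}\lesssim[q]\le\Norm{q}$ on $L^2_0(\Omega)$. We then recover the two-sided bound of \cite[Theorem~3.5]{KZ} for a clamped medium. Theorem~\ref{T:biot} also covers infinite strips and layers, cusps and fractal boundaries, and it is uniform for thin or perforated domains. Unlike \cite{KZ}, we do not treat traction boundary conditions.
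\end{remark}

\section{Further consequences}\label{S:further}

\subsection{Approximation of divergence-free fields}
Let $V$ be the closure in $\bbU$ of the divergence-free fields in $C_c^\infty(\Omega)^d$, and let $\widehat V:=\{v\in\bbU\mid\Div v=0\}$. Clearly $V\subseteq\widehat V$.

\begin{theorem}[Density]\label{T:density}
If $\Omega\subseteq\R^d$ is any open set of finite measure, then $V=\widehat V$, that is, \eqref{E:intro-density} holds.

For a general open set, $V=\widehat V$ holds if and only if every $c$ with $E(c)<\infty$ admits a sequence $(c_k)$ with $c_k\circ\pi\in L^2(\Omega)$ and $E(c-c_k)\to0$.
\end{theorem}

\begin{proof}
We compare the annihilators of the two spaces in $\bbU^*$. By de Rham's theorem, a functional in $\bbU^*$ vanishes on $V$ if and only if it is the gradient of some $p\in L^2_{\mathrm{loc}}(\Omega)$, see \cite[Section~III.5]{Galdi}. The annihilator of $\widehat V=\ker\calD$ is the closure of $\calD^*L^2(\Omega)$. By Theorem~\ref{T:main}, the identity $V=\widehat V$ is therefore equivalent to
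\[
\inf_{q\in L^2(\Omega)}[p-q]=0\qquad\text{whenever }[p]<\infty.
\]
The functions with $[p]<\infty$ are exactly those of the form $p=q_0+c\circ\pi$, with $q_0\in L^2(\Omega)$ and $E(c)<\infty$. For such a function, we exchange the infimum over $q$ with the one in \eqref{E:network} and obtain
\[
\inf_{q\in L^2(\Omega)}[p-q]^2=\inf\{E(c-c')\mid c'\circ\pi\in L^2(\Omega)\}.
\]
This proves the criterion.

If $|\Omega|<\infty$, take $c_k:=\max\{-k,\min\{c,k\}\}$. Then $c_k\circ\pi$ is bounded, hence in $L^2(\Omega)$. Each term of $E(c-c_k)$ tends to zero and is dominated by the corresponding term of $E(c)$. Thus $E(c-c_k)\to0$.
\end{proof}

\begin{corollary}[Uniqueness for the Stokes problem]
Let $|\Omega|<\infty$. If $u\in H^1_0(\Omega)^d$ and $p\in L^2_{\mathrm{loc}}(\Omega)$ satisfy $-\Delta u+\nabla p=0$ and $\Div u=0$ in the sense of distributions, then $u=0$.
\end{corollary}

\begin{proof}
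We have $\int\nabla u:\nabla v=0$ for all $v\in V$, and $u\in\widehat V=V$.
\end{proof}

\subsection{The classical inf-sup condition}
For $|\Omega|<\infty$, we define the spectral gap of the network by
\[
\Lambda(\Omega):=\inf_c\frac{E(c)}{\min_{a\in\R}\int_\Omega|c\circ\pi-a|^2},
\]
where $c$ ranges over the bounded functions for which the denominator is positive.

\begin{corollary}[Inf-sup constant]\label{C:beta}
For every open set of finite measure, the best constant in \eqref{E:necas} satisfies
\[
\beta(\Omega)^2\eqsim\min\{1,\Lambda(\Omega)\}.
\]
In particular, $\Div:H^1_0(\Omega)^d\to L^2_0(\Omega)$ is onto if and only if $\Lambda(\Omega)>0$.
\end{corollary}

\begin{proof}
We have $\beta\le1$. Taking for $p$ the function $c\circ\pi$ minus its mean, Theorem~\ref{T:main} gives $\beta^2\lesssim\Lambda$. For the lower bound, it suffices to consider bounded $p\in L^2_0(\Omega)$. Truncating $c$ at $\pm\Norm{p}_{L^\infty}$ increases neither term in \eqref{E:network}, so $c$ can be taken bounded as well. If $\Lambda>0$, we have
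\[
\Norm{p}^2\le2\Norm{p-c\circ\pi}^2+2\min_a\int_\Omega|c\circ\pi-a|^2\le2\Norm{p-c\circ\pi}^2+\frac2\Lambda E(c).
\]
Hence $\min\{1,\Lambda\}\Norm{p}^2\le2[p]^2\lesssim|p|_*^2$. The last claim follows from the closed range theorem.
\end{proof}

\subsection{Drag and capacity}
Let $d\ge3$, let $K$ be compact and let $\xi$ be a unit vector. Denote by $\dot H^1$ the completion of $C_c^\infty(\R^d)$ in the norm $\Norm{\nabla\cdot}$. The Newtonian capacity and the Stokes drag of $K$ are
\begin{align*}
\operatorname{Cap}(K)&:=\inf\{\Norm{\nabla w}^2\mid w\in\dot H^1,\ w=1\text{ q.e. on }K\},\\
\operatorname{Drag}_\xi(K)&:=\inf\{\Norm{\nabla v}^2\mid v\in(\dot H^1)^d,\ \Div v=0,\ v=\xi\text{ q.e. on }K\}.
\end{align*}
Hubbard and Douglas \cite{HD} proposed to estimate the drag of a body by its capacity. Up to a dimensional factor, this is correct for every shape.

\begin{corollary}[Drag]
We have $\operatorname{Cap}(K)\le\operatorname{Drag}_\xi(K)\lesssim\operatorname{Cap}(K)$.
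\end{corollary}

\begin{proof}
The first bound follows by considering $v\cdot\xi$. For the second one, let $w$ be the Newtonian equilibrium potential of $K$, and set
\[
\psi:=\min\{1,\max\{2w/t_1-1,0\}\},\qquad g:=\xi\cdot\nabla\psi.
\]
Since $\psi$ has compact support, $g$ has zero mean. It vanishes a.e.\ outside $\{w\le t_1\}$. The comparison principle gives $w_Q\le w$ for all $Q$, so \eqref{E:t1} shows $\pi=\infty$ a.e.\ on $\{w\le t_1\}$. Thus $\int gq=\int g\,(q-c\circ\pi)$ for all $q\in L^2(\Omega)$ and all $c$. It follows that
\[
\Big|\int gq\Big|\le\Norm{g}\,[q]\lesssim\Norm{g}\,|q|_*.
\]
By duality, there is $z\in\bbU$ with $\Div z=g$ and $\Norm{\nabla z}\lesssim\Norm{g}$. The field $v:=\psi\xi-z$ is admissible, and $\Norm{\nabla v}\lesssim\Norm{\nabla w}$.
\end{proof}

\section{Conclusions and outlook}

The dual norm of the pressure gradient is equivalent to a scalar network energy in every open set, with constants depending only on the dimension. This makes the inf-sup theory for the clamped Biot equations independent of the geometry. It also reduces the surjectivity of the divergence and the density of smooth divergence-free fields to properties of a weighted graph, and the density always holds in sets of finite measure.

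We have not tried to make the constants small. For preconditioning the Stokes and Biot equations in complex geometries, one would need a discrete counterpart of Theorem~\ref{T:main} and a practical choice of the threshold. The extension to $W^{1,q}_0$ with $q\neq2$ is another natural question. Traction boundary conditions require a different idea, because Korn's inequality then depends on the domain as well.

\begin{thebibliography}{99}

\bibitem{ADM} G.~Acosta, R.~G. Dur\'an and M.~A. Muschietti, \emph{Solutions of the divergence operator on John domains}, Adv. Math. 206 (2006).

\bibitem{AH} D.~R. Adams and L.~I. Hedberg, \emph{Function Spaces and Potential Theory}, Springer, 1996.

\bibitem{All} G.~Allaire, \emph{Homogenization of the Navier--Stokes equations in open sets perforated with tiny holes I, II}, Arch. Rational Mech. Anal. 113 (1991).

\bibitem{BB} J.~Bourgain and H.~Brezis, \emph{On the equation $\Div Y=f$ and application to control of phases}, J. Amer. Math. Soc. 16 (2003).

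\bibitem{DW} G.~Del Nin and B.~Wu, \emph{Approximation of divergence-free vector fields vanishing on rough planar sets}, arXiv preprint, 2024.

\bibitem{Dob} M.~Dobrowolski, \emph{On the LBB constant on stretched domains}, Math. Nachr. 254/255 (2003).

\bibitem{DMRT} R.~Dur\'an, M.~A. Muschietti, E.~Russ and P.~Tchamitchian, \emph{Divergence operator and Poincar\'e inequalities on arbitrary bounded domains}, Complex Var. Elliptic Equ. 55 (2010).

\bibitem{Fatt} I.~Fatt, \emph{The network model of porous media}, Trans. AIME 207 (1956).

\bibitem{Galdi} G.~P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{Hey} J.~G. Heywood, \emph{On uniqueness questions in the theory of viscous flow}, Acta Math. 136 (1976).

\bibitem{HD} J.~B. Hubbard and J.~F. Douglas, \emph{Hydrodynamic friction of arbitrarily shaped Brownian particles}, Phys. Rev. E 47 (1993).

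\bibitem{JKK} R.~Jiang, A.~Kauranen and P.~Koskela, \emph{Solvability of the divergence equation implies John via Poincar\'e inequality}, Nonlinear Anal. 101 (2014).

\bibitem{KZ} C.~Kreuzer and P.~Zanotti, \emph{Inf-sup theory for the quasi-static Biot's equations in poroelasticity}, arXiv:2407.02932.

\bibitem{LS} O.~A. Ladyzhenskaya and V.~A. Solonnikov, \emph{Some problems of vector analysis and generalized formulations of boundary-value problems for the Navier--Stokes equations}, Zap. Nauchn. Sem. LOMI 59 (1976).

\bibitem{Ler} A.~K. Lerner, \emph{A pointwise estimate for the local sharp maximal function with applications to singular integrals}, Bull. Lond. Math. Soc. 42 (2010).

\bibitem{Maz} V.~Maz'ya, \emph{Sobolev Spaces with Applications to Elliptic Partial Differential Equations}, 2nd ed., Springer, 2011.

\bibitem{SKKM} E.~Sande, T.~Koch, M.~Kuchta and K.-A. Mardal, \emph{On a robust inf-sup condition for the Stokes problem in slender domains -- with application to preconditioning}, arXiv preprint.

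\bibitem{Str} J.-O. Str\"omberg, \emph{Bounded mean oscillation with Orlicz norms and duality of Hardy spaces}, Indiana Univ. Math. J. 28 (1979).

\bibitem{Sve} V.~\v{S}ver\'ak, \emph{On optimal shape design}, J. Math. Pures Appl. 72 (1993).

\bibitem{Temam} R.~Temam, \emph{Navier--Stokes Equations. Theory and Numerical Analysis}, North-Holland, 1977.

\bibitem{Wan} A.~Wannebo, \emph{Hardy inequalities}, Proc. Amer. Math. Soc. 109 (1990).

\end{thebibliography}

\end{document}
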